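\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\ep}{\epsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Haar}{\operatorname{Haar}}
\newcommand{\dN}{\Delta(N)}

\begin{document}

\title[Unipotent flows and degenerate ends]{Invariant Radon measures for unipotent flows and Kleinian groups with degenerate ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\PSL_2(\C)$, let $\G_1<G$ be a cocompact lattice, and let $\G_2<G$ be a finitely generated Zariski dense discrete subgroup. For geometrically finite $\G_2$, Mohammadi and Oh classified the conservative ergodic Radon measures on $\G_1\ba G\times\G_2\ba G$ invariant under the diagonal action of a horospherical subgroup. We classify the ergodic invariant Radon measures when $\G_2$ is also allowed to have thick degenerate ends. A fourth, non-algebraic family appears. It comes from ends that converge rapidly to the infinite cyclic cover of a virtual fibration of $\G_1\ba\bH^3$. For every $\G_1$ we construct a group $\G_2$ for which this family is non-empty.
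\end{abstract}

\maketitle

\section{Introduction}

By Ratner's theorem \cite{Ra2}, a finite ergodic invariant measure of a unipotent flow is algebraic. For infinite Radon measures, most of what is known concerns horospherical subgroups. See \cite{Bu,Ro,Wi} for geometrically finite quotients, \cite{Sa,LL,La} for geometrically infinite ones, and \cite{CK} for higher rank. In this paper we treat a non-horospherical unipotent action on a geometrically infinite quotient. Its invariant Radon measures can still be classified, but they are not all built from products and closed orbits.

\medskip

Let $G=\PSL_2(\C)$. Let $\G_1<G$ be a cocompact lattice, and let $\G_2<G$ be a finitely generated Zariski dense discrete subgroup of infinite covolume. We take both groups to be torsion-free, as one may after passing to a finite cover. Put
\[
X_i=\G_i\ba G,\qquad M_i=\G_i\ba\bH^3,\qquad Z=X_1\times X_2,
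\]
and let $\pi:Z\to X_2$ be the projection. We write
\[
n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad
v_z=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad
\ell_\lambda=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix},\quad a_t=\ell_{e^t},
\]
and $N=\{n_z\}$, $D=\{\ell_\lambda\}$, $P=DN$. The diagonal embedding of $G$ in $G\times G$ is denoted by $\Delta$.

A \emph{Burger--Roblin measure}, or \emph{BR measure}, is an $N$-invariant ergodic Radon measure that is not supported on a closed $N$-orbit. Landesberg \cite[Theorem 1.1 and \S1.3]{La} proved that every BR measure on $X_2$ is given in Iwasawa coordinates by
\begin{equation}\label{br}
e^{st}\,d\nu\,d\vartheta\,dt\,dn .
\end{equation}
Here $d\vartheta$ is Haar measure on the circle $\{\ell_\lambda:|\lambda|=1\}$, and $\nu$ is a non-atomic $\G_2$-conformal measure of dimension $s$ on the limit set. We call $s$ the \emph{dimension} of the BR measure.

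Benoist and Quint \cite{BQ} classified the $\Delta(G)$-invariant Radon measures on $Z$. For $\dN$, the following is known.

\begin{thm}[Mohammadi--Oh \cite{MO2}]\label{mo}
Suppose that $\G_2$ is geometrically finite. Up to a scalar and a translation by $N\times\{e\}$, every infinite, conservative, ergodic $\dN$-invariant Radon measure $\mu$ on $Z$ is of one of the following types.
\begin{enumerate}
\item $\mu=m^{\Haar}\times m$, where $m$ is a BR measure on $X_2$.
\item For some $g_0\in G$ the group $\G'=\G_2\cap g_0^{-1}\G_1g_0$ has finite index in $\G_2$, and $\mu$ is the image of a BR measure on $\G'\ba G$ under $\G'g\mapsto(\G_1g_0g,\G_2g)$.
\item There is a closed orbit $x_2N\cong N_0\ba N$ such that
\[
\mu=\int_{N_0\ba N}(\eta\times\delta_{x_2})\Delta(n)\,dn .
\]
Here $\eta$ is an $N_0$-invariant ergodic probability measure on $X_1$. It is a point mass, the invariant measure on a compact orbit of a conjugate of $\PSL_2(\R)$, or $m^{\Haar}$.
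\end{enumerate}
\end{thm}

The paper \cite{MO2} also covers $\PSL_2(\R)$, where every finitely generated discrete group is geometrically finite. Our aim is to go beyond geometric finiteness in $\PSL_2(\C)$.

By the tameness theorem \cite{Ag1,CG}, the non-cuspidal part of $M_2$ has finitely many ends, each of them geometrically finite or degenerate. We call a degenerate end \emph{thick} if it does not abut a cusp and the injectivity radius is bounded below on it. It then has a neighborhood $S\times[0,\infty)$ with $S$ a closed surface.

To describe the new measures, fix a left-invariant Riemannian distance $d$ on $G$ and write $\sigma^g=g^{-1}\sigma g$. A \emph{fiber subgroup} $\Sigma<\G_1$ is the fundamental group of the fiber in a finite cover of $M_1$ that fibers over the circle. Given a homomorphism $\varrho:\Sigma\to\G_2$, let $Z_\varrho\subset Z$ be the image of the set of pairs $(g_1,g_2)$ such that, for every compact $\Omega\subset G$,
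\begin{equation}\label{zrho}
\sup\bigl\{d\bigl(\sigma^{g_1a_t},\varrho(\sigma)^{g_2a_t}\bigr):\ \sigma\in\Sigma,\ \sigma^{g_1a_t}\in\Omega\bigr\}=o(e^{-t})\qquad(t\to+\infty).
\end{equation}
Thus $\varrho$ matches the short loops along two geodesic rays with error $o(e^{-t})$. The set $Z_\varrho$ is $\Delta(P)$-invariant, and its fibers over $X_2$ are countable (Lemma \ref{countable}).

\begin{thm}\label{main}
Suppose that every degenerate end of $M_2$ is thick. Up to a scalar and a translation by $N\times\{e\}$, every ergodic $\dN$-invariant Radon measure $\mu$ on $Z$ is of type {\rm(1)}, {\rm(2)} or {\rm(3)}, or of the following type.
\begin{enumerate}
\item[(4)] There are a BR measure $m$ on $X_2$, a fiber subgroup $\Sigma<\G_1$, and a homomorphism $\varrho:\Sigma\to\G_2$ that is not conjugation by an element of $G$, such that
\begin{equation}\label{graph}
\mu=\int_{X_2}\frac1k\sum_{y\in F(x)}\delta_{(y,x)}\,dm(x).
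\end{equation}
Here $F$ is a $P$-equivariant Borel map from an $m$-conull set to the $k$-point subsets of $X_1$, and its graph lies in $Z_\varrho$.
\end{enumerate}
In case {\rm(4)}, $\Sigma$ is conjugate to a finite index subgroup of a geometric limit of $\G_2$ along a degenerate end. For each $m$, only countably many measures of types {\rm(2)} and {\rm(4)} project to $m$.
\end{thm}

So the list in Theorem \ref{mo} remains complete unless a geometric limit along an end of $M_2$ is commensurable, up to conjugacy, to a fiber subgroup of $\G_1$. Our second theorem shows that type (4) cannot be omitted.

\begin{thm}\label{exist}
For every cocompact lattice $\G_1$ there are a singly degenerate closed surface group $\G_2$, with injectivity radius bounded below, and a number $s_0>2$ with the following property. For every $s>s_0$, the space $X_2$ carries a BR measure of dimension $s$, and every such measure is the projection of a measure of type {\rm(4)} with $k=1$. These measures on $Z$ are infinite, conservative and ergodic. None of them is a translate of a measure of type {\rm(1)}, {\rm(2)} or {\rm(3)}.
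\end{thm}

In particular, Theorem \ref{mo} is false for general finitely generated $\G_2$. The earlier joining theorems for horospherical actions, namely \cite{Ra1} for lattices, \cite{MO1,Wa} for geometrically finite groups and \cite{Pa} for abelian covers, produce only algebraic joinings. Degenerate ends that are not thick are not treated here.

Theorem \ref{main} is proved with Ratner's polynomial drift \cite{Ra1}, which was adapted to BR measures in \cite{MO1}. That adaptation relies on a finite Bowen--Margulis--Sullivan measure, whereas in our setting almost every geodesic may diverge. In Section \ref{rec} we control return times through geometric limits instead, using a reparametrization of horospheres from Landesberg and Lindenstrauss \cite{LL}. Theorem \ref{exist} uses McMullen's degenerate groups \cite{Mc}, whose ends approach a cyclic cover exponentially fast. The main point is to show that the exponent, measured against distance, is strictly greater than $1$.

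\section{Recurrence and growth of return times}\label{rec}

In Sections \ref{rec} and \ref{drift}, the group $\G_2$ is geometrically infinite, its degenerate ends are thick, and $m$ is a BR measure on $X_2$. The critical exponent of $\G_2$ is $2$ by \cite{Ca1}, so $m$ has dimension $s\ge2$ by \cite{Su}. By \eqref{br}, $m(B\ell_\lambda)=|\lambda|^{s-2}m(B)$ for Borel sets $B$. Since $\nu$ has no atoms, the $N$-action is essentially free and every orbit is null. Being ergodic, the action is therefore conservative.

Let $o=(0,1)$ in the upper half-space. The \emph{ray} of $x=\G_2g$ is the projection to $M_2$ of $\{ga_to:t\ge0\}$, and its endpoint is $g\infty$. We write $G_x=\G_2^g$ for the stabilizer of $x$. We choose $d$ so that right multiplication by $a_t$ is $e^{|t|}$-Lipschitz.

Fix a compact set $K\subset X_2$ of positive measure, and normalize $m$ so that $m(K)=1$. For $B\subset X_2$ and $W\subset\C$, put
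\[
I_x(B,W)=\operatorname{area}\{z\in W:xn_z\in B\},\qquad V_x(T)=I_x(K,\{|z|\le T\}).
\]
For a.e.\ $x$ we have $V_x(T)\to\infty$. Hochman's ratio ergodic theorem (\cite{Ho}; see \cite[Theorem 2.1]{LL}) gives, for each $f\in L^1(m)$ and a.e.\ $x$,
\begin{equation}\label{ratio}
\frac1{V_x(T)}\int_{|z|\le T}f(xn_z)\,dz\longrightarrow\int f\,dm .
\end{equation}
We always take $x$ to satisfy \eqref{ratio} for the indicator functions of a fixed compact exhaustion of $X_2$.

A sequence $t_i\to\infty$ is \emph{thick for $x$} if the groups $G_{xa_{t_i}}$ converge geometrically to a discrete group with limit set $\hC$. This section is devoted to the following result.

\begin{prop}\label{growth}
For $m$-a.e.\ $x$ the following hold.
\begin{enumerate}
\item There is $R>1$ such that $V_x(T)>0$ and $V_x(T/R)\le\frac12V_x(T)$ for all $T\ge R$.
\item If $(t_i)$ is thick for $x$, then $V_x(r'e^{t_i})=O(V_x(re^{t_i}))$ for all $r,r'>0$.
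\end{enumerate}
\end{prop}

We first recall the geometry of a thick degenerate end $E\cong S\times[0,\infty)$. Suppose that the ray of $x=\G_2g$ leaves through $E$. Lift its tail to a ray $\tilde c(t)$ in the universal cover of $E$, and develop this cover into $\bH^3$ so that $\tilde c(t)\mapsto ga_to$. Let $\Pi=\pi_1(E)$, and let $\iota:\Pi\to\G_2$ be the holonomy, which need not be injective. For $\sigma\in\Pi$, let $|\sigma|_t$ be the distance from $\tilde c(t)$ to $\sigma\tilde c(t)$, and put $h_t(\sigma)=\iota(\sigma)^{ga_t}\in G_{xa_t}$.

\begin{lem}\label{ends}
Every point of $E$ lies within bounded distance of a level surface of bounded diameter. Every sequence $t_i\to\infty$ has a subsequence along which $G_{xa_{t_i}}$ converges geometrically to a doubly degenerate closed surface group $\G_\infty$, and there are isomorphisms $\psi_i:\G_\infty\to\Pi$ such that
\begin{enumerate}
\item $h_{t_i}(\psi_i\eta)\to\eta$ for every $\eta\in\G_\infty$;
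\item for $\sigma_i\in\Pi$, the sequence $|\sigma_i|_{t_i}$ is bounded if and only if $\psi_i^{-1}\sigma_i$ takes finitely many values.
\end{enumerate}
\end{lem}

\begin{proof}
This is \cite[Lemma 6.2]{BS1} and \cite[Lemma 6.20]{BS2}, written in terms of groups. There the whole manifold is thick, but the argument takes place inside $E$, as we recall. The filling theorem \cite{Ca2} and the lower bound on the injectivity radius provide the level surfaces. Two disjoint level surfaces bound a product. So a geometric limit along $E$ is an increasing union of such products, and the approximating almost-isometries induce isomorphisms $\psi_i$ onto $\pi_1(E)$. The injectivity radius of the limit is bounded above, so the limit is doubly degenerate. Properties (1) and (2) follow by transporting loops of bounded length by the almost-isometries.
\end{proof}

\begin{lem}\label{cases}
Either the ray of a.e.\ $x$ leaves through one fixed degenerate end, or the ray of a.e.\ $x$ is recurrent and the limit set of $\G_2$ is $\hC$. In both cases, for a.e.\ $x$, every sequence $t_i\to\infty$ has a subsequence that is thick for $x$, or along which $xa_{t_i}$ goes to infinity in a rank two cusp.
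\end{lem}

\begin{proof}
Almost every endpoint is a non-parabolic limit point. The corresponding ray stays near the convex core and is not eventually contained in a cusp. So if it diverges, it leaves through a degenerate end. By ergodicity, almost all rays behave in the same way.

If they are recurrent, then $\sum_{\gamma\in\G_2} e^{-sd(o,\gamma o)}=\infty$ by the shadow lemma and Borel--Cantelli. As $s\ge2$, the domain of discontinuity is then empty. Hence all ends of the non-cuspidal part are degenerate. Since they are thick, there are no rank one cusps. The last assertion now follows from Lemma \ref{ends}.
\end{proof}

For $h\in G$ and $z\in\C$ with $h(z)\ne\infty$, matrix multiplication gives
\begin{equation}\label{bruhat}
hn_z=n_{h(z)}\,\ell_{h'(z)}\,v_{1/(z-h^{-1}\infty)}.
\end{equation}
Suppose that $t_i\to\infty$ and that $h_i\in G_{xa_{t_i}}$ converges to $h$. Let $W\subset\C$ be compact with $\infty\notin h(W)$. Put $T_i=e^{t_i}$ and $z^*=T_ih_i(z/T_i)$. For $z\in T_iW$ and large $i$, \eqref{bruhat} gives
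\begin{equation}\label{repar}
a_{t_i}h_ia_{-t_i}\,n_z=n_{z^*}\,\ell\,v,\qquad\text{and hence}\qquad xn_z=xn_{z^*}\,\ell\,v .
\end{equation}
Here $\ell$ stays in a compact subset of $D$, and $v\to e$ uniformly in $z$. The Jacobian of $z\mapsto z^*$ is bounded above and below. So for every open $W'\supset h(W)$ there is a compact $K'\subset X_2$ such that
\begin{equation}\label{compare}
I_x(K,T_iW)=O\bigl(I_x(K',T_iW')\bigr).
\end{equation}

The next lemma is needed only in the cusps.

\begin{lem}\label{bj}
For every compact $B\subset X_2$ there are a compact $B'\subset X_2$ and $C>0$ such that, for all $y\in B$ and $0<\ep\le1$,
\[
\operatorname{area}\{|z|\le C:yn_z\ell_\ep\in B'\}\ge\ep^{1/2}/C .
\]
\end{lem}

\begin{proof}
By Bishop and Jones \cite{BJ}, the endpoints of rays that are bounded in $M_2$ form a set whose Hausdorff dimension is the critical exponent, here $2$. So there is a compact set $\Lambda\subset\hC$ of dimension greater than $3/2$ such that all rays from $o$ to $\Lambda$ project into one compact set. By Frostman's lemma, $\Lambda$ carries a probability measure giving mass $O(\ep^{3/2})$ to balls of radius $\ep$.

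Write $y=\G_2g$ with $g$ in a fixed compact set. For $C$ large, $g^{-1}\Lambda\cap\{|z|\le C-1\}$ carries at least half of the mass. Its $\ep$-neighborhood therefore has area $\gg\ep^{-3/2}\ep^2$. For $z$ in this neighborhood, $gn_z\ell_\ep o$ is at bounded distance from one of the rays.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
We begin with (2). The limit group acts minimally on $\hC$. So $\{|z|\le r'\}$ is covered by finitely many compact sets, each mapped into $\{|z|<r\}$ by an element of the limit group. Now apply \eqref{compare} and \eqref{ratio}.

For (1), it suffices by iteration to find $j$ such that $V_x(jT)\ge(1+1/j)V_x(T/j)$ for all $T\ge j^2$. If there is no such $j$, then there are $T_i=e^{t_i}\ge i^2$ with $V_x(iT_i)/V_x(T_i/i)\to1$. By \eqref{ratio}, this implies
\begin{equation}\label{flat}
V_x(rT_i)\sim V_x(T_i),\qquad I_x(K',T_iW)=o(V_x(T_i))
\end{equation}
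for every $r>0$ and all compact sets $K'\subset X_2$ and $W\subset\C\setminus\{0\}$. Pass to a subsequence as in Lemma \ref{cases}.

Suppose that some sequence $h_i\in G_{xa_{t_i}}$ converges to an element $h$ with $h(0)\notin\{0,\infty\}$. Then \eqref{compare}, applied to a small disc about $0$, contradicts \eqref{flat}. This disposes of thick sequences.

In the remaining case, $a_{t_i}o$ lies in a horoball of $G_x$ that covers a fixed rank two cusp neighborhood, and its depth tends to infinity. Let $c_i\in\C$ be the base point of this horoball and $S_i$ its Euclidean diameter. Then $S_i/T_i\to\infty$. We may assume that $c_i/T_i\to c\in\hC$. Since the depth tends to infinity, every parabolic element fixing $c$ is a limit of elements of $G_{xa_{t_i}}$. If $c\ne0$, the previous paragraph applies. So assume $c=0$.

Let $\jmath\in G$ be the map $z\mapsto-1/z$, and put $x_i=xn_{c_i}\ell_{S_i}\jmath$. The orbit $x_iN$ is a flat torus isometric to the boundary of the cusp neighborhood. By \eqref{bruhat},
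\[
xn_{c_i+\zeta}=x_i\,n_{-S_i/\zeta}\,\ell_{S_i/\zeta^2}\,v_{1/\zeta}.
\]
For $1\le r\le T_i$, let $A_i(r)=\{r\le|z-c_i|\le2r\}$. Let $J_i(B,r)$ be the proportion of points $u\in x_iN$ with $u\ell_{S_i/r^2}\in B$. The map $\zeta\mapsto-S_i/\zeta$ sends $\{r\le|\zeta|\le2r\}$, with bounded distortion, onto an annulus that is large compared with the torus. Hence, with $\Omega=\{\ell_\lambda v_z:\frac14\le|\lambda|\le1,\ |z|\le1\}$,
\[
I_x(B,A_i(r))\ll r^2J_i(B\Omega^{-1},r),\qquad r^2J_i(B,r)\ll I_x(B\Omega,A_i(r)).
\]
Apply Lemma \ref{bj} with $B=K\Omega^{-1}$ and $\ep=r^2/T_i^2$, and average over the compact $N$-orbit $x_iN\ell_{S_i/r^2}$. This gives $J_i(B,r)\ll(T_i/r)J_i(B',T_i)$. Therefore
\[
I_x(K,A_i(r))\ll\frac r{T_i}\,I_x(B'\Omega,A_i(T_i)),
\]
uniformly in $i$ and $r$. Sum over $r=T_i/2,T_i/4,\dots$, as long as $r\ge1$. Since $c_i=o(T_i)$, we obtain
\[
V_x(T_i/2)\le4\pi+O\bigl(I_x(B'\Omega,\{T_i/2\le|z|\le3T_i\})\bigr).
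\]
This again contradicts \eqref{flat}.
\end{proof}

\section{Polynomial drift and equivariant set-valued maps}\label{drift}

Let $\mu$ be an ergodic $\dN$-invariant Radon measure on $Z$ with $\pi_*\mu=m$. We also write $d$ for the Hausdorff distance between finite subsets of $X_1$. In this section we prove the following.

\begin{thm}\label{dich}
Either $\mu=m^{\Haar}\times m$, or a translate of $\mu$ by $N\times\{e\}$ has the form \eqref{graph} for a $P$-equivariant map $F$. In the second case, for a.e.\ $x$, every sequence $(t_i)$ that is thick for $x$ and every bounded sequence $h_i\in G_{xa_{t_i}}$ satisfy
\begin{equation}\label{almost}
d\bigl(F(x)a_{t_i}h_i,\ F(x)a_{t_i}\bigr)=o(e^{-t_i}).
\end{equation}
\end{thm}

For $w=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$ in $\fg=\mathfrak{sl}_2(\C)$, put $\|w\|_T=|\alpha|T+|\gamma|T^2$. This vanishes exactly on $\fn=\operatorname{Lie}(N)$.

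\begin{lem}\label{poly}
Let $R>1$ and $\delta>0$. Suppose that $w_i\to0$ and $\|w_i\|_{S_i}\ge\delta$. Then there are $T_i\le S_i$, with $T_i\to\infty$, such that the following holds. Whenever $T_i/R\le|z_i|\le T_i$, the sequence $n_{-z_i}\exp(w_i)n_{z_i}$ is bounded, and each of its limit points is $n_u$ for some $u$ with $0<|u|\le2\delta$.
\end{lem}

\begin{proof}
We have
\[
n_{-z}wn_z=\begin{pmatrix}\alpha-\gamma z&\beta+p(z)\\\gamma&-\alpha+\gamma z\end{pmatrix},\qquad p(z)=2\alpha z-\gamma z^2.
\]
For $w=w_i$, define $T^*\le S_i$ by $\|w\|_{T^*}=\delta$. Then $T^*\to\infty$. For $|z|\le T^*$ we have $|p(z)|\le2\delta$ and $|\gamma z|\le\delta/T^*\to0$.

Let $r=|2\alpha/\gamma|\in[0,\infty]$. For one of the two choices $T_i=T^*$ and $T_i=T^*/(5R)$, the interval $[T_i/R,T_i]$ misses $(r/2,2r)$. For $|z|$ in that interval,
\[
|p(z)|\ge\tfrac12\max(|2\alpha z|,|\gamma z^2|)\ge\tfrac14\|w\|_{|z|}\ge\delta/(100R^4).\qedhere
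\]
\end{proof}

\begin{cor}\label{nodrift}
Fix $R>1$ and $\delta_0>0$. Let $F_i\subset X_1$ be finite sets, and let $y_i\in F_i$, $w_i\to0$ and $\ep_i\to0$. Suppose that each annulus $\{T/R\le|z|\le T\}$ with $R\le T\le S_i$ contains a point $z$ such that $F_in_z$ is $\delta_0$-separated and $y_i\exp(w_i)n_z$ is within $\ep_i$ of $F_in_z$. Then $\|w_i\|_{S_i}\to0$.
\end{cor}

\begin{proof}
Otherwise apply Lemma \ref{poly} along a subsequence, with $\delta$ small compared with $\delta_0$ and with the injectivity radius of $X_1$. Choose $z_i$ as in the hypothesis. The distance from $y_i\exp(w_i)n_{z_i}$ to $y_in_{z_i}$ is then bounded below and less than $\delta_0/2$. So its distance to $F_in_{z_i}$ is bounded below, a contradiction.
\end{proof}

\subsection{Finite fibers}
Disintegrate $\mu=\int\mu_x\times\delta_x\,dm(x)$. Let $U$ be the closed group of those $n\in N$ for which $(n,e)$ preserves $\mu$. Call $(y,x)$ \emph{generic} for $\mu$ if
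\[
\frac1{V_x(T)}\int_{|z|\le T}f(yn_z,xn_z)\,dz\to\mu(f)\qquad\text{for all }f\in C_c(Z).
\]
By the ratio ergodic theorem, $\mu$-a.e.\ point is generic. If $(y,x)$ is generic for $\mu$, then $(yn,x)$ is generic for the translate $\mu\cdot(n,e)$. So if both points are generic for $\mu$, then $n\in U$.

\begin{lem}\label{nonatomic}
If the measures $\mu_x$ are a.e.\ non-atomic, then $\mu=m^{\Haar}\times m$.
\end{lem}

\begin{proof}
We first show that $U$ is not discrete. Choose a compact set $L\subset X_1\times K$ of generic points with $\mu(L)>0.9$. There are $R$ and a set $L'\subset L$ of positive measure such that every $(y,x)\in L'$ satisfies Proposition \ref{growth}(1) with this $R$, and
\[
\operatorname{area}\{|z|\le T:(yn_z,xn_z)\in L\}\ge0.8\,V_x(T)\qquad(T\ge R).
\]
Some fiber of $L'$ is uncountable. So $L'$ contains points $(y,x)$ and $(y\exp w_i,x)$ with $0\ne w_i\to0$. If $w_i\in\fn$ infinitely often, then $U$ is not discrete.

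Otherwise fix $\delta>0$, choose $S_i$ with $\|w_i\|_{S_i}=\delta$, and let $T_i$ be given by Lemma \ref{poly}. The return times of $x$ to $K$ in $\{T_i/R\le|z|\le T_i\}$ have area at least $0.5\,V_x(T_i)$. Those at which one of our two points misses $L$ have area at most $0.4\,V_x(T_i)$. So both points lie in $L$ at some time $z_i$ in the annulus. In the limit we obtain $q\in L$ with $q(n_u,e)\in L$ and $0<|u|\le2\delta$. Thus $n_u\in U$. As $\delta$ is arbitrary, $U$ is not discrete.

Hence $U$ contains a one-parameter group $U_0$, and a.e.\ $\mu_x$ is $U_0$-invariant. As in \cite{MO2}, we now apply Ratner's theorem \cite{Ra2}. A $U_0$-ergodic probability measure on $X_1$ other than $m^{\Haar}$ is the invariant measure on a compact orbit of a conjugate of $\PSL_2(\R)$ containing $U_0$. That conjugate preserves a unique line in $\C$ parallel to $U_0$, and so determines a point of $\C/U_0\cong\R$. Translating the measure by $n_z$ moves this point by $-\chi(z)$, where $\chi:\C\to\R$ is the quotient map.

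The weight of the non-Haar components of $\mu_x$ is an invariant function of $x$, hence constant. Suppose that it is positive. These components then define a finite measure on $\R$; let $q(x)$ be its least median. For each $z$ we have $q(xn_z)=q(x)-\chi(z)$ a.e. Since $m$ is invariant under $\ell_{\sqrt{-1}}$, the map $Q(x)=(q(x),q(x\ell_{\sqrt{-1}}))$ is defined a.e. It satisfies $Q(xn_z)=Q(x)-\chi'(z)$ for a linear isomorphism $\chi':\C\to\R^2$. So for every $C$, the return times to $\{|Q|\le C\}$ have finite area. This contradicts conservativity. Therefore $\mu_x=m^{\Haar}$ a.e.
\end{proof}

The function $(y,x)\mapsto\mu_x(\{y\})$ is invariant, hence constant. So if $\mu$ is not the product measure, it has the form \eqref{graph} for some $k$ and some essentially $N$-equivariant $F$. We assume this for the rest of the section.

\subsection{Equivariance under $P$}
For $\ell\in D$, put $F_\ell(x)=F(x\ell)\ell^{-1}$, and let $\mu_\ell$ be the corresponding measure \eqref{graph}. It is a multiple of $\mu\cdot\Delta(\ell)^{-1}$, so it is ergodic. We claim that the subgroup
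\[
D'=\{\ell\in D:\mu_\ell=\mu\cdot(n,e)\text{ for some }n\in N\}
\]
is all of $D$. As $D$ is connected, it suffices to show that every sequence $\ell^{(i)}\to e$ meets $D'$.

By Lusin's theorem, $F_{\ell^{(i)}}\to F$ in measure on $K$. Pass to a subsequence and apply Egorov's theorem. We get $L\subset K$ with $m(L)>0.9$, on which the convergence is uniform and the sets $F(x)$ are $\delta_0$-separated for some $\delta_0>0$.

Choose a typical $x\in L$ and a point $y\in F(x)$. There are $w_i\to0$ with $y\exp w_i\in F_{\ell^{(i)}}(x)$. We may assume that $(y,x)$ is generic for $\mu$ and that $(y\exp w_i,x)$ is generic for $\mu_{\ell^{(i)}}$. By \eqref{ratio} and Proposition \ref{growth}(1), for some $R$ the set $\{z:xn_z\in L\}$ meets every annulus $\{T/R\le|z|\le T\}$, $T\ge R$, in positive area. So Corollary \ref{nodrift} applies for every choice of $S_i$. This forces $w_i\in\fn$ for large $i$. Then $\mu_{\ell^{(i)}}=\mu\cdot(\exp w_i,e)$ by genericity, which proves the claim.

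The group $U$ is discrete, because the fibers are finite. By the claim it is normalized by $D$, so it is trivial. Consider the group of pairs $(n\ell,\ell)$, with $n\in N$ and $\ell\in D$, that preserve $\mu$ up to a scalar. It projects isomorphically onto $D$, so it is abelian. Its first coordinates form an abelian group of affine maps of $\C$ containing a dilation. They therefore have a common fixed point $u\in\C$, and the group is $\{(n_u\ell n_{-u},\ell):\ell\in D\}$.

Replace $\mu$ by $\mu\cdot(n_u,e)$. Then $F(xp)=F(x)p$ a.e.\ for each $p\in P$. By \cite[Proposition B.5]{Zi}, we may assume that this holds everywhere on a $P$-invariant conull set.

\subsection{Proof of \eqref{almost}}
Choose increasing compact subsets $L_j$ of this conull set, with conull union, such that on each $L_j$ the map $F$ is continuous and Proposition \ref{growth}(1) holds with a single constant $R_j$. Let $x$ satisfy Proposition \ref{growth}. Let it also satisfy \eqref{ratio} for all the sets $K'\setminus L_j$, with $K'$ in our compact exhaustion.

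Arguing along subsequences, we may assume that $h_i$ converges to an element $h$ of the limit group. We may also assume that $h(0)\ne\infty$. Indeed, if $h''$ is an element of the limit group with $h''(0)\notin\{0,\infty\}$, then neither $hh''^{-1}$ nor $h''$ sends $0$ to $\infty$, and \eqref{almost} is preserved under products of bounded sequences.

Fix $r>0$ such that $h$ has no pole in $\{|z|\le2r\}$, and use the notation of \eqref{repar}. Let $\lambda$ be area measure restricted to $\{z:xn_z\in K\}$. Consider the points $z$ with $|z|\le2rT_i$ and $xn_z\in K$. Call such a point \emph{good} if $xn_z$ and $xn_{z^*}$ both lie in $L_j$, and let $\mathcal B_i$ be the set of the others.

For all these points, $xn_{z^*}$ lies in a compact set $K'\supset K$ and $|z^*|\le r'T_i$, where $K'$ and $r'\ge2r$ do not depend on $i$ or $j$. By \eqref{ratio} and Proposition \ref{growth}(2),
\[
\limsup_i\frac{\lambda(\mathcal B_i)}{V_x(rT_i)}\le C\,m(K'\setminus L_j),
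\]
with $C$ independent of $j$. By the Besicovitch covering theorem, the centers of discs $B$ with $\lambda(B\cap\mathcal B_i)>\frac14\lambda(B)$ form a set of $\lambda$-measure $O(\lambda(\mathcal B_i))$. Fix $j$ large. Then for every large $i$ there is a good point $z_i$, with $|z_i|\le rT_i$, that is not such a center. Since $xn_{z_i}\in L_j$, it follows that every annulus
\[
\{T/R_j\le|z-z_i|\le T\},\qquad R_j\le T\le rT_i,
\]
contains a good point.

Put $F_i'=F(x)a_{t_i}h_ia_{-t_i}$. For good $z$, \eqref{repar} gives
\[
F_i'n_z=F(xn_{z^*}\ell)\,v,\qquad F(x)n_z=F(xn_{z^*}\ell v).
\]
By equivariance, $F$ is uniformly continuous on $L_jD_0$ for every compact $D_0\subset D$. Hence $d(F_i'n_z,F(x)n_z)\to0$ uniformly over good $z$. Moreover, the sets $F(x)n_z$ with $z$ good are uniformly separated.

Taking $z=z_i$, we get a bijection $y\mapsto y'$ from $F(x)$ to $F_i'$ such that $y'n_{z_i}=yn_{z_i}\exp w_i$ with $w_i\to0$. Corollary \ref{nodrift}, applied to the sets $F(x)n_{z_i}$, gives $\|w_i\|_{rT_i}\to0$. So the entries of $w_i$ satisfy $\beta=o(1)$, $\alpha=o(T_i^{-1})$ and $\gamma=o(T_i^{-2})$. In other words, $a_{-t_i}w_ia_{t_i}=o(T_i^{-1})$. Finally,
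\[
y'a_{t_i}=ya_{t_i}\cdot n_{z_i/T_i}\exp(a_{-t_i}w_ia_{t_i})\,n_{-z_i/T_i}
\]
and $|z_i/T_i|\le r$. This proves \eqref{almost}, and with it Theorem \ref{dich}. \qed

\section{Proof of Theorem \ref{main}}

We will use the following standard fact several times.

\begin{lem}\label{rigid}
A finite tuple in $G$ that generates a Zariski dense subgroup has a neighborhood $\mathcal U$ and a constant $C$ with the following property. If $(h_j)$ and $(h_j^u)$ both lie in $\mathcal U$, then $d(u,e)\le C\max_jd(h_j,h_j^u)$.
\end{lem}

\begin{proof}
If $\mathcal U$ is small, then $u$ almost fixes three distinct attracting fixed points of fixed words in the tuple. So $u$ is close to $e$. Near $e$, use the injectivity of the map $w\mapsto(\operatorname{Ad}(h_j)w-w)_j$.
\end{proof}

The normalizer of a fiber subgroup $\Sigma$ is cocompact in $G$. So there are a compact set $\Omega_0\subset G$ and constants $\ep_0,C_0>0$ such that, for all $g,u\in G$ and $\ep\le\ep_0$,
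\begin{equation}\label{unif}
d(h,h^u)\le\ep\ \text{ for all }h\in\Sigma^g\cap\Omega_0\quad\Longrightarrow\quad d(u,e)\le C_0\ep .
\end{equation}

\begin{lem}\label{countable}
For each $g_2$, only countably many $g_1$ satisfy \eqref{zrho}. If $\varrho(\sigma)=\sigma^{g_0}$ for all $\sigma$, then the only one is $g_1=g_0g_2$.
\end{lem}

\begin{proof}
Let $\Omega$ be a compact set containing $\Omega_0^u$ whenever $d(u,e)\le1$. Let $A_j$ be the set of solutions $g_1$ for which the supremum in \eqref{zrho} is at most $\min(\ep_0/2,1/(4C_0))$ for all $t\ge j$. For $g_1,g_1'\in A_j$, put $u_t=(g_1a_t)^{-1}g_1'a_t$.

By \eqref{unif}, if $t\ge j$ and $d(u_t,e)\le1$, then $d(u_t,e)\le1/2$. So if $d(u_j,e)\le1$, then by continuity $d(u_t,e)\le1$ for all $t\ge j$. Now \eqref{zrho} and \eqref{unif} give $d(u_t,e)=o(e^{-t})$, which forces $u_0=e$. Thus each $A_j$ is discrete, and their union is countable.

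For the second assertion, apply \eqref{unif} in the same way to $u_t=(g_1a_t)^{-1}g_0g_2a_t$.
\end{proof}

\subsection{First reductions}
Let $\mu$ be as in Theorem \ref{main}. Since $X_1$ is compact, $m=\pi_*\mu$ is an $N$-invariant ergodic Radon measure.

Suppose that $m$ is supported on a closed orbit $x_2N\cong N_0\ba N$. Then $\mu$ is induced from an $N_0$-invariant ergodic probability measure $\eta$ on $X_1$. If $N_0$ is trivial, then $\eta$ is a point mass. Otherwise, let $N_1$ be the real span of $N_0$, and average $\eta$ over the torus $N_0\ba N_1$. By Ratner's theorem, the average is $m^{\Haar}$ or the invariant measure on a compact orbit of a conjugate of $\PSL_2(\R)$. By Moore's theorem it is $N_0$-ergodic, so it equals $\eta$. Thus $\mu$ is of type (3).

Now let $m$ be a BR measure. If $\G_2$ is geometrically finite, then $\mu$ is infinite and conservative, and Theorem \ref{mo} applies. Otherwise, by Theorem \ref{dich}, we may assume that $\mu$ has the form \eqref{graph}, where $F$ is $P$-equivariant and satisfies \eqref{almost}. Fix a typical $x$. For some $c>0$,
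\begin{equation}\label{sep}
F(x)a_t\ \text{ is $ce^{-t}$-separated for all }t\ge0 .
\end{equation}
The error in \eqref{almost} is of smaller order than this separation. We treat the two cases of Lemma \ref{cases} in turn.

\subsection{The case of recurrent rays}
Write $xa_{t_i}=x_\infty g_i$ with $t_i\to\infty$ and $g_i\to e$. The sequence $(t_i)$ is thick for $x$. Put $F_i=F(x)a_{t_i}g_i^{-1}$. By \eqref{almost}, $d(F_ih,F_i)=o(e^{-t_i})$ for each $h\in G_{x_\infty}$. By \eqref{sep}, each such $h$ induces a permutation of $F(x)$ for large $i$. After passing to a diagonal subsequence, these permutations are eventually independent of $i$, and they define an action of $G_{x_\infty}$ on $F(x)$.

Let $y\in F(x)$, and let $\G'$ be its stabilizer for this action. It has index at most $k$, so it is finitely generated and Zariski dense. The points $y_i=ya_{t_i}g_i^{-1}$ satisfy $d(y_ih,y_i)=o(e^{-t_i})$ for $h\in\G'$. We may assume that $y_i=y_\infty u_i$ with $u_i\to e$. Then $\G'$ fixes $y_\infty$, and $d(h,h^{u_i})=o(e^{-t_i})$ for $h\in\G'$. By Lemma \ref{rigid}, $d(u_i,e)=o(e^{-t_i})$. It follows that
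\[
y_\infty g_ia_{-t_i}\longrightarrow y .
\]
Each point on the left has a $G_x$-orbit with at most $k$ elements. This is a closed condition, so it holds for $y$ as well.

Thus $(y,x)\in(\G_1g_0,\G_2)\Delta(G)$ for some $g_0$ with $[\G_2:\G_2\cap g_0^{-1}\G_1g_0]\le k$. There are only countably many such $g_0$, since each is determined by the homomorphism it induces from a finite index subgroup of $\G_2$ to $\G_1$. By ergodicity, $\mu$ is carried by one of these closed orbits. So $\mu$ is of type (2).

\subsection{The case of divergent rays}
Suppose that the ray of $x=\G_2g_2$ leaves through the degenerate end $E$. We use the notation of Lemma \ref{ends}, and put $\Pi_t(R)=\{\sigma\in\Pi:|\sigma|_t\le R\}$. There is $R_0$ such that, for all large $t$:
\begin{itemize}
\item $\Pi_t(R_0)$ generates $\Pi$, with defining relators of uniformly bounded length;
\item for each $R$, the elements of $\Pi_t(R)$ have uniformly bounded word length in $\Pi_t(R_0)$.
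\end{itemize}
Indeed, suppose that one of these statements failed along a sequence $t_i\to\infty$. Pass to a subsequence as in Lemma \ref{ends}. Part (2) of that lemma and a finite presentation of $\G_\infty$ then give a contradiction.

Let $\tilde F\subset G$ be the preimage of $F(x)$. It is a union of $k$ cosets $\G_1g$. Fix $R$. By \eqref{almost}, \eqref{sep} and Lemma \ref{ends}, for large $t$, for $\sigma\in\Pi_t(R)$ and for $g\in\tilde F$, there is a unique element $g*_t\sigma\in\tilde F$ with
\begin{equation}\label{star}
d\bigl((g*_t\sigma)a_t,\ ga_th_t(\sigma)\bigr)=o(e^{-t}),
\end{equation}
uniformly in $\sigma$ and $g$. Uniqueness has three consequences for large $t$. The operation $*_t$ commutes with left multiplication by $\G_1$. It is multiplicative on words of any fixed length. Finally, $g*_t\sigma=g*_{t'}\sigma$ when $|t-t'|\le1$.

By the bounded presentation, $*_t$ extends from $\Pi_t(R_0)$ to a right action of $\Pi$ on $\tilde F$. By the third consequence, this action does not depend on $t$ once $t$ is large; we denote it by $*$. By the bound on word lengths, for every $R$ it agrees with $*_t$ on $\Pi_t(R)$ for large $t$.

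Fix $g_1\in\tilde F$. The stabilizer $\Pi'$ of the coset $\G_1g_1$ has index at most $k$ in $\Pi$. The formula $g_1*\sigma=\theta(\sigma)g_1$ defines a homomorphism $\theta:\Pi'\to\G_1$, and \eqref{star} becomes
\begin{equation}\label{theta}
\sup_{\sigma\in\Pi'\cap\Pi_t(R)}d\bigl(\theta(\sigma)^{g_1a_t},\ \iota(\sigma)^{g_2a_t}\bigr)=o(e^{-t})\qquad\text{for every }R .
\end{equation}

We now identify $\theta$. Given any $t_i\to\infty$, pass to a subsequence as in Lemma \ref{ends}. We may assume that $\G'=\psi_i^{-1}(\Pi')$ is independent of $i$, and that $q_i=\gamma_ig_1a_{t_i}$ converges to some $q$, for suitable $\gamma_i\in\G_1$. For $\eta\in\G'$, \eqref{theta} shows that $\gamma_i\theta(\psi_i\eta)\gamma_i^{-1}\to q\eta q^{-1}$. The group $\G_1$ is discrete and $\G'$ is finitely generated. So for large $i$, equality holds for all $\eta$ at once. That is,
\begin{equation}\label{exact}
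\theta(\psi_i\eta)^{g_1a_{t_i}}=\eta^{q^{-1}q_i}\qquad(\eta\in\G').
\end{equation}
Hence $\theta$ is injective, and $\Sigma=\theta(\Pi')$ is conjugate to the finite index subgroup $\G'$ of $\G_\infty$. By the covering theorem of Thurston and Canary \cite{Ca2}, a doubly degenerate closed surface subgroup of $\G_1$ is a fiber subgroup. So $\Sigma$ is one.

By \eqref{exact} and Lemma \ref{ends}(2), if $\theta(\sigma_i)^{g_1a_{t_i}}$ is bounded, then so is $|\sigma_i|_{t_i}$. Therefore \eqref{theta} says that $(g_1,g_2)$ satisfies \eqref{zrho} for $\varrho=\iota\circ\theta^{-1}$. There are countably many pairs $(\Sigma,\varrho)$, and each $Z_\varrho$ is $\dN$-invariant. So $\mu$ is carried by a single $Z_\varrho$.

If $\varrho$ is not a conjugation, then $\mu$ is of type (4). Suppose that $\varrho(\sigma)=\sigma^{g_0}$. Then $\Sigma^{g_0}$ is a doubly degenerate subgroup of $\G_2$. Since $M_2$ has infinite volume, the covering theorem shows that it has finite index. By Lemma \ref{countable}, $Z_\varrho=(\G_1g_0,\G_2)\Delta(G)$, so $\mu$ is of type (2).

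\subsection{Countability}
Take the union of all the sets $Z_\varrho$ and all the closed orbits occurring in type (2). It has countable fibers over $X_2$. Integrating counting measure on these fibers against $m$ gives a $\sigma$-finite measure. The ergodic measures of types (2) and (4) that project to $m$ are absolutely continuous with respect to it, and they are mutually singular. So there are only countably many. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{exist}}

By Agol's virtual fibering theorem \cite{Ag2}, $\G_1$ has a finite index subgroup $\G=\Sigma\rtimes\langle\tau\rangle$, where $\Sigma$ is a fiber subgroup. Let $\deg:\G\to\mathbb Z$ be the homomorphism with kernel $\Sigma$ and $\deg\tau=1$. Let $\psi(\sigma)=\tau\sigma\tau^{-1}$, and put
\[
\kappa=\inf\bigl\{\operatorname{length}(\gamma)/\deg\gamma:\ \gamma\in\G,\ \deg\gamma>0\bigr\}>0,
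\]
where length means translation length in $\bH^3$. We use the following result of McMullen.

\begin{thm}[{\cite[Chapter 3]{Mc}}]\label{mc}
There is a discrete faithful representation $\varrho:\Sigma\to G$ with the following properties. The manifold $\varrho(\Sigma)\ba\bH^3$ has one degenerate end and one convex cocompact end, and its injectivity radius is bounded below. As $n\to+\infty$, the conjugacy classes of $\varrho\circ\psi^n$ converge to that of the inclusion $\Sigma\subset G$.
\end{thm}

The representation is obtained by iterating the monodromy on a Bers slice. We take $\G_2=\varrho(\Sigma)$, and denote the degenerate end by $E$.

\subsection{The rate of convergence}
McMullen showed that the convergence in Theorem \ref{mc} is exponential, and Kapovich \cite{Ka} proved that the limit is a hyperbolic fixed point of $\psi$. We need the following quantitative form of this. The exponent $\kappa$ corresponds to the decay rate in the inflexibility estimates of Brock and Bromberg \cite{BB}. For our purposes it is essential that the endpoints are included.

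\begin{prop}\label{vanish}
If $\lambda\in\C$ and $e^{-\kappa}\le|\lambda|\le e^\kappa$, then $H^1(\G,\fg\otimes\lambda^{\deg})=0$.
\end{prop}

Call $f:\bH^3\to\R$ \emph{admissible} if it is $1$-Lipschitz and $f(\gamma p)=f(p)+\kappa\deg\gamma$ for all $\gamma\in\G$.

\begin{lem}\label{lip}
There is an admissible $f$ with $|df|<1$ on a set of positive volume.
\end{lem}

\begin{proof}
The function $f(p)=\inf_\gamma\bigl(d(p,\gamma o)+\kappa\deg\gamma\bigr)$ is finite and admissible. Suppose that the lemma fails. The average of two admissible functions is admissible, so by strict convexity any two of them differ by a constant.

Fix $r>0$ smaller than the injectivity radius of $\G\ba\bH^3$. Let $B$ be the ball of radius $r$ about a point $p$. Replace $f$ on $B$, and equivariantly on its translates, by either of the functions
\[
\min_{q\in\partial B}\bigl(f(q)+d(\cdot,q)\bigr),\qquad\max_{q\in\partial B}\bigl(f(q)-d(\cdot,q)\bigr).
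\]
The result is admissible, so it equals $f$. Hence there are points $q_\pm(p)\in\partial B$ with $f(q_\pm(p))=f(p)\pm r$. Any two such points are antipodal. So they are unique, and they depend continuously on $p$.

The function $f$ increases at unit speed along the segment $[q_-(p),q_+(p)]$. If $p'$ is an interior point of this segment, then $q_-(p)$, $p'$ and $q_+(p')$ are aligned, because $f$ is $1$-Lipschitz. So these segments fit together into a $\G$-invariant continuous foliation by geodesics. But by a theorem of Zeghib \cite{Ze}, a closed hyperbolic $3$-manifold has no continuous foliation by geodesics.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Write $\lambda=e^{b\kappa}\zeta$ with $-1\le b\le1$ and $|\zeta|=1$. Let $\mathcal E$ be the flat bundle on $\G\ba\bH^3$ with holonomy $\operatorname{Ad}\otimes\zeta^{\deg}$, equipped with its standard Hermitian metric.

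The flat differential splits as $d=d^\nabla+\mathsf T$, where $\nabla$ is a metric connection and $\mathsf T$ is algebraic. Identify a fiber of $\mathcal E$ with the complexified tangent space, and let $(e_j)$ be an orthonormal frame. The unit infinitesimal translation along $e_j$ acts by $\sqrt{-1}\,e_j\times$, and $\mathsf T=\sqrt{-1}\sum_je^j\wedge(e_j\times\,\cdot\,)$. The formula of Matsushima and Murakami \cite{MM} reads
\[
\|d\omega\|^2+\|d^*\omega\|^2=\|d^\nabla\omega\|^2+\|(d^\nabla)^*\omega\|^2+\|\mathsf T\omega\|^2+\|\mathsf T^*\omega\|^2 .
\]
View a $1$-form $\omega$ as a complex $3\times3$ matrix. Then $|\mathsf T\omega|^2=|\omega^t-(\operatorname{tr}\omega)I|^2=|\omega|^2+|\operatorname{tr}\omega|^2$. So all $\mathcal E$-valued $1$-forms of class $W^{1,2}$ satisfy
\begin{equation}\label{gap}
\|d\omega\|^2+\|d^*\omega\|^2\ge\|\omega\|^2 .
\end{equation}

Let $f$ be as in Lemma \ref{lip}. The forms with values in $\fg\otimes\lambda^{\deg}$ are the forms $e^{bf}\omega$ with $\omega$ valued in $\mathcal E$. Suppose that there is a non-zero cohomology class. Its $L^2$ representatives form a closed affine subspace that does not contain $0$. Choose the representative $e^{bf}\omega$ for which $\|\omega\|$ is least. It is closed, and $\omega$ is orthogonal to $e^{-bf}d(e^{bf}u)$ for every smooth section $u$ of $\mathcal E$. That is,
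\[
d\omega=-b\,df\wedge\omega,\qquad d^*\omega=-b\,\omega(\operatorname{grad}f).
\]
By ellipticity, $\omega\in W^{1,2}$. By \eqref{gap},
\[
\|\omega\|^2\le\|d\omega\|^2+\|d^*\omega\|^2=b^2\int|df|^2|\omega|^2\le\|\omega\|^2 .
\]
So equality holds in \eqref{gap}. Hence $\omega$ is an eigenform of the Laplacian of $\mathcal E$, and is therefore real analytic. Equality on the right shows that $\omega$ vanishes a.e.\ on $\{|df|<1\}$, which has positive volume. Thus $\omega=0$, a contradiction.
\end{proof}

Since $H^0(\Sigma,\fg)=0$, inflation and restriction identify $H^1(\G,\fg\otimes\lambda^{\deg})$ with the $\tau$-invariants of $H^1(\Sigma,\fg)\otimes\lambda$. So $\psi$ has no eigenvalue on $H^1(\Sigma,\fg)$ with modulus in $[e^{-\kappa},e^\kappa]$.

Near the inclusion, the conjugacy classes of representations of $\Sigma$ form a manifold with tangent space $H^1(\Sigma,\fg)$. An orbit that converges to a hyperbolic fixed point lies on its stable manifold. Hence there are $\beta>\kappa$ and elements $b_n\in G$, $n\ge0$, such that the representations $\varrho_n(\sigma)=\varrho(\psi^n\sigma)^{b_n}$ satisfy
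\begin{equation}\label{rate}
d(\varrho_n(\sigma),\sigma)=O_\sigma(e^{-\beta n})\qquad(\sigma\in\Sigma).
\end{equation}
We will prove Theorem \ref{exist} with $s_0=2\beta/(\beta-\kappa)$.

\subsection{An asymptotic isometry}
For $\gamma=\sigma\tau^n$ with $\sigma\in\Sigma$ and $n\ge0$, put $\Phi(\gamma)=\varrho(\sigma)b_n$. Then, for all $\sigma\in\Sigma$,
\begin{equation}\label{phi}
\Phi(\sigma\gamma)=\varrho(\sigma)\Phi(\gamma),\qquad\varrho(\gamma\sigma\gamma^{-1})^{\Phi(\gamma)}=\varrho_{\deg\gamma}(\sigma).
\end{equation}

\begin{lem}\label{asym}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item For each $\eta\in\G$, we have $d(\Phi(\gamma\eta),\Phi(\gamma)\eta)=O_\eta(e^{-\beta\deg\gamma})$ as $\deg\gamma\to\infty$.
\item For each $\kappa'>\kappa$, we have $d(\G_2o,\Phi(\gamma)o)\le\kappa'\deg\gamma+O(1)$.
\item Every $g\in G$ that lies over $E$ is within bounded distance of some $\Phi(\gamma)$.
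\item If $\deg\gamma_i\to\infty$, $\deg\gamma_i'\to\infty$ and $\Phi(\gamma_i)^{-1}\Phi(\gamma_i')$ is bounded, then $\gamma_i^{-1}\gamma_i'$ takes finitely many values.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\eta\in\Sigma$ we have $\Phi(\gamma\eta)=\Phi(\gamma)\varrho_{\deg\gamma}(\eta)$, so this is \eqref{rate}. For $\eta=\tau$, put $u=\tau^{-1}b_n^{-1}b_{n+1}$. It conjugates $\sigma\mapsto\varrho_n(\psi\sigma)^\tau$ to $\varrho_{n+1}$. Both representations are $O(e^{-\beta n})$-close to the inclusion on a finite generating set. So $d(u,e)=O(e^{-\beta n})$ by Lemma \ref{rigid}. The general case follows, since $\Sigma$ and $\tau$ generate $\G$.

(2) Let $p_n=\G_2b_no\in M_2$. Taking a high power of a suitable element, we find $\eta$ of degree $q>0$ with $d(o,\eta o)<\kappa'q$. By (1), $d(p_n,p_{n+q})\le\kappa'q$ for large $n$.

(3) Fix $\sigma\ne e$ in $\Sigma$. The elements $\psi^n\sigma$ are pairwise non-conjugate in $\Sigma$, because $\G$ contains no $\mathbb Z^2$. By \eqref{rate}, $\varrho(\psi^n\sigma)$ is represented by a loop of bounded length at $p_n$. So $p_n$ leaves every compact set and stays within bounded distance of the convex core. It therefore leaves through $E$. By (1) it moves in bounded steps, so it passes near each of the level surfaces in Lemma \ref{ends}.

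(4) We may assume that $\gamma_i=\tau^{n_i}$. Put $\eta_i=\gamma_i^{-1}\gamma_i'$. By \eqref{phi}, the sequence $\varrho_{n_i}(\eta_i\sigma\eta_i^{-1})$ is bounded for each $\sigma\in\Sigma$. The algebraic limit $\Sigma$ of the $\varrho_n$ is doubly degenerate, so it is also their geometric limit \cite[\S9]{Ca2}. As the $\varrho_n$ are faithful and uniformly discrete, it follows that $\eta_i\sigma\eta_i^{-1}$ takes finitely many values. Since $\Sigma$ is finitely generated and has trivial centralizer, $\eta_i$ takes finitely many values too.
\end{proof}

\subsection{Burger--Roblin measures of large dimension}

\begin{lem}\label{escape}
For every $s>2$ there is a BR measure of dimension $s$ on $X_2$. For any such measure, a.e.\ $\G_2g$ satisfies
\[
\liminf_{t\to\infty}\ \frac1t\,d(\G_2o,ga_to)\ge1-\frac2s .
\]
\end{lem}

\begin{proof}
Following Sullivan \cite{Su}, normalize the finite measures $\sum_{\gamma\in\G_2}e^{-sd(o,\gamma b_no)}\delta_{\gamma b_no}$ and take a weak limit as $n\to\infty$. The limit is a conformal measure of dimension $s$ on the limit set. Formula \eqref{br} turns it into an $N$-invariant Radon measure $m'$.

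As $\G_2$ has no parabolic elements, no $N$-orbit based in the limit set is closed \cite[\S1.1]{La}. So almost every ergodic component $m_\omega$ of $m'$ is a BR measure, of some dimension $s_\omega$. For compact $B$ and all $t\in\R$,
\[
\int e^{(s_\omega-2)t}\,m_\omega(B)\,d\omega=m'(Ba_t)=e^{(s-2)t}m'(B).
\]
This forces $s_\omega=s$ a.e.

Now let $\nu$ be any conformal probability measure of dimension $s$, and let $(\nu_q)_{q\in\bH^3}$ be the associated conformal density. The total mass of $\nu_q$ is a $\G_2$-invariant function of $q$, so it is at most $e^{sd(\G_2o,q)}$. If $d(o,q)=t$, the shadow of the unit ball about $q$, seen from $o$, therefore has $\nu$-measure $O(e^{-st}e^{sd(\G_2o,q)})$.

The sphere of radius $t$ is covered by $O(e^{2t})$ unit balls. So the rays from $o$ that are within $\alpha t$ of $\G_2o$ at time $t$ have measure $O(e^{(2-s+s\alpha)t})$. For $\alpha<1-2/s$, this is summable over integers $t$, and Borel--Cantelli finishes the proof.
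\end{proof}

\subsection{Construction of the measure}
Let $s>s_0$, so that $(1-2/s)\beta>\kappa$. Let $m$ be a BR measure of dimension $s$. Let $\G_2g$ be a point whose ray leaves through $E$ at the speed given by Lemma \ref{escape}. Such points form a $P$-invariant conull set.

For large integers $j$, use Lemma \ref{asym}(3) to choose $\gamma_j\in\G$ so that $u_j=\Phi(\gamma_j)^{-1}ga_j$ is bounded. By Lemma \ref{asym}(2), there is $\ep>0$ such that
\[
\beta\deg\gamma_j\ge(1+\ep)j\qquad\text{for large }j.
\]
Put $\varphi_j=\gamma_j\Phi(\gamma_j)^{-1}$, so that $\varphi_jga_j=\gamma_ju_j$. By Lemma \ref{asym}(4), the elements $\gamma_j^{-1}\gamma_{j+1}$ lie in a finite set. So Lemma \ref{asym}(1) gives
\begin{equation}\label{cauchy}
d(\varphi_{j+1}ga_j,\ \varphi_jga_j)=O(e^{-(1+\ep)j}).
\end{equation}
For $t\le j$, right multiplication by $a_{t-j}$ is $e^{j-t}$-Lipschitz. Hence
\[
d(\varphi_{j+1}ga_t,\varphi_jga_t)=O(e^{-t-\ep j}).
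\]
Summing over $j$, we see that $\varphi_j$ converges to some $\varphi\in G$, and that
\begin{equation}\label{shadow}
d(\varphi ga_j,\ \gamma_ju_j)=O(e^{-(1+\ep)j}).
\end{equation}

The estimate \eqref{cauchy} also compares any two choices of the $\gamma_j$, so $\varphi$ does not depend on the choice. A choice that works for $g$ works for $gp$, for every $p\in P$. So $\varphi$ depends only on the endpoint $\xi=g\infty$, and it is a Borel function of $\xi$. By \eqref{phi},
\[
\varphi(\varrho(\sigma)\xi)=\sigma\,\varphi(\xi)\,\varrho(\sigma)^{-1}\qquad(\sigma\in\Sigma).
\]
Therefore
\[
F(\G_2g)=\G_1\,\varphi(g\infty)\,g
\]
is a well-defined $P$-equivariant map to $X_1$.

We check that its graph lies in $Z_\varrho$. Suppose that $\sigma^{\varphi ga_j}$ lies in a fixed compact set. By \eqref{shadow}, $\eta=\sigma^{\gamma_j}$ lies in a fixed finite subset of $\Sigma$, and $\sigma^{\varphi ga_j}$ is within $O(e^{-(1+\ep)j})$ of $\eta^{u_j}$. By \eqref{phi} and \eqref{rate}, the same is true of $\varrho(\sigma)^{ga_j}=\varrho_{\deg\gamma_j}(\eta)^{u_j}$. This gives \eqref{zrho} for integer $t$, and hence for all $t$.

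Let $\mu$ be the image of $m$ under $x\mapsto(F(x),x)$. It is a $\dN$-invariant Radon measure. It is ergodic and conservative because $m$ is. It is infinite because $a_t$ rescales $m$ by $e^{(s-2)t}$. The homomorphism $\varrho$ is not a conjugation, since $\Sigma$ is doubly degenerate and $\G_2$ is singly degenerate. So $\mu$ is of type (4).

No translate of $\mu$ is of type (1), since its fibers are points. No translate is of type (3), since it projects to a BR measure. Finally, by the covering theorem, a finitely generated geometrically infinite subgroup of $\G_1$ has limit set $\hC$. So no finite index subgroup of $\G_2$ is conjugate into $\G_1$, and $Z$ carries no measure of type (2). This proves Theorem \ref{exist}. \qed

\end{document}
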